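\documentclass{amsart}
\usepackage{amssymb,amsthm}

\title{Generic sets in non-abelian groups and uniform doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{Theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

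\begin{document}

\begin{abstract}
Let $G$ be a connected group generated by a definably compact set in an o-minimal expansion of a field. We prove that $G$ has a definable generic set if and only if the eigenvalues of its adjoint representation are finite, and that in this case $G^{00}$ exists and $G/G^{00}$ is a real Lie group of the same dimension as $G$. This gives the non-abelian form of a conjecture of Eleftheriou and Peterzil, and extends Pillay's conjecture to connected approximate subgroups. Over the reals we remove the definability assumption: in a connected Lie group of polynomial growth, a bounded power of every path-connected symmetric set containing the identity is an approximate subgroup, with bounds depending only on the dimension. We deduce the uniform doubling conjecture of Eldredge, Gordina and Saloff-Coste.
\end{abstract}

\maketitle

\section{Introduction}

Groups definable in an o-minimal expansion $M$ of a real closed field are close relatives of real Lie groups. The most precise expression of this is Pillay's conjecture, proved in \cite{BOPP,HPP}. If $M$ is sufficiently saturated and $G$ is definably compact, then $G$ has a smallest type-definable subgroup of bounded index, called $G^{00}$, and $G/G^{00}$ is a compact Lie group of dimension $\dim(G)$.

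The group generated by a definable set is in general only locally definable, and one would like to know when it still has such a Lie quotient. A necessary condition is the existence of a definable \emph{generic} set, that is, a set of which finitely many left translates cover any given definable subset. Recall that a symmetric set $Y$ containing $1$ is a \emph{$K$-approximate subgroup} if $K$ left translates of $Y$ cover $Y^2$. If $X$ is definable, symmetric and contains $1$, then $\langle X\rangle$ has a definable generic set exactly when some power $X^m$ is an approximate subgroup.

\begin{conjecture}[Eleftheriou and Peterzil \cite{EP1}]\label{ep-conj}
Every connected definably generated abelian group has a definable generic set.
\end{conjecture}

For these groups, having a generic set is equivalent to the existence of $G^{00}$, and to being a cover of a definable group \cite{EP1}. Berarducci, Edmundo and Mamino \cite{BEM} showed that it is also equivalent to a convexity property. The conjecture was verified for subgroups of $(M^n,+)$ in \cite{EP2}, and for semialgebraically generated subgroups of abelian semialgebraic groups in \cite{BEP}.

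Without commutativity, a group with a generic set need not cover a definable group \cite[Example 8.1]{BEM}. On the positive side, \cite[Proposition 7.8]{HPP} produces \emph{some} small open subgroup with a Lie quotient. Baro, Eleftheriou and Peterzil asked what happens to the whole group.

\begin{question}[\cite{BEP}]\label{bep-q}
Does every definably generated group have a definable generic set?
\end{question}

There is an obstruction (Example \ref{affine}). Our first result says that, for connected groups generated by a definably compact set, it is the only one, and that in its absence the conclusion of Pillay's conjecture holds. An element of $M[\sqrt{-1}]$ is called finite if its absolute value is bounded by an integer.

\begin{Theorem}[see Theorem \ref{main-def}]
Let $G$ be a connected locally definable group generated by a definably compact set. Then $G$ has a definable generic set if and only if all eigenvalues of all the maps $\Ad(g)$, $g\in G$, are finite. In this case $G^{00}$ exists and $G/G^{00}$ is a connected real Lie group of dimension $\dim(G)$.
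\end{Theorem}

It is also asked in \cite{BEP} whether some iterated sumset of an arbitrary smooth curve in $\R^n$ is an approximate subgroup, and no uniformity was expected at that level of generality. Our second result shows that over the reals connectedness alone suffices, in every Lie group, and that the bounds are uniform.

\begin{Theorem}[see Theorem \ref{main-real}]
For all $d$ and $\lambda\geq1$ there are $m$ and $K$ with the following property. Let $X$ be a path-connected symmetric subset, containing $1$, of a real Lie group of dimension $d$. Suppose that for all $n$ and all $g\in X^n$ the eigenvalues of $\Ad(g)$ have absolute value at most $\lambda^n$. Then $X^m$ is a $K$-approximate subgroup.
\end{Theorem}

The results of \cite{Hr,BGT} describe sets which are assumed to be approximate subgroups. Here that property is the conclusion. In a compact group, and in any connected Lie group of polynomial growth, the hypothesis holds with $\lambda=1$. Taking for $X$ a ball, we settle the following problem from geometric analysis.

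\begin{conjecture}[Eldredge, Gordina and Saloff-Coste \cite{EGS}]\label{egs}
For every compact connected Lie group $G$ there is a constant $D$ such that $\vol B(2r)\leq D\vol B(r)$ for all $r>0$ and all left-invariant Riemannian metrics on $G$.
\end{conjecture}

The difficulty is that these metrics have no common lower curvature bound. To my knowledge the conjecture was known only for tori, for $\mathrm{SU}(2)$, and for quotients of $\mathrm{SU}(2)\times\R^n$ \cite{EGS,EGS2}. We prove it with a constant depending only on the dimension, for all connected Lie groups of polynomial growth and all left-invariant length metrics (Corollary \ref{doubling}). It follows that the first Laplace eigenvalue of a compact homogeneous Riemannian manifold is comparable to $\diam^{-2}$, with constants depending only on the dimension (Corollary \ref{homog}). See \cite{La} for earlier partial results on this estimate.

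Section \ref{prelim} collects background material. In Section \ref{convexity} we treat abelian quotients by the method of \cite{BEM}, obtaining the necessary convexity from the Borsuk--Ulam theorem. Both main theorems use this step. The first is proved in Sections \ref{linear} and \ref{generic} by a rescaling argument, which makes up for the absence of an exponential map. The second is proved in Section \ref{real}, which can be read directly after Section \ref{convexity}. Applications are in Section \ref{metrics}, and examples in Section \ref{examples}.

\section{Locally definable groups}\label{prelim}

Let $M$ be a sufficiently saturated o-minimal expansion of a real closed field. We write $\OO$ for the ring of finite elements, $\mu$ for its ideal of infinitesimals, and $\st\colon\OO\to\R$ for the standard part. On $M^k$ we use the sup norm $|x|$. We put $B_r=\{x:|x|\leq r\}$, where $r$ is always a positive rational. A \emph{box} is a product of non-degenerate closed intervals with rational endpoints. By saturation, a definable condition which holds on $\mu^k$ holds on some $B_r$.

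For locally definable groups, their topology and connectedness we follow \cite[Section 2]{BEM}. As in the definable case \cite{PPS}, such a group is a $C^p$ manifold for any fixed $p$, and locally definable homomorphisms are $C^p$ and of constant rank. So $G$ has a Lie algebra $\fg$ and an adjoint representation. If $G$ is connected, the kernel of $\Ad$ is the centre, because $\Ad(g)=1$ forces $x\mapsto gxg^{-1}x^{-1}$ to have zero differential everywhere.

If $H\leq G$ is a locally definable subgroup, the topologies of $H$ and $G$ agree on each definable $Y\subseteq H$. Indeed, let $y\in Y$, let $W$ be a non-empty definable open subset of $H$, and let $a\in W$ have maximal dimension over all the data. Near $a$ the set $Wy^{-1}Y$ coincides with $W$ and the two topologies agree on it. Now translate by $ya^{-1}$.

By a \emph{continuum} in a group we mean a definably compact, definably connected set containing $1$. A group is connected and generated by a definably compact set if and only if it is generated by a continuum, which can be taken symmetric.

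When $G^{00}$ exists, $G/G^{00}$ carries the logic topology. It is locally compact, images of definable sets are compact, and the image of a definable set containing $G^{00}$ is a neighbourhood of $1$ \cite[Section 7]{HPP}.

\begin{fact}[{\cite[Theorem 3.9]{EP1}}]\label{ep}
Let $G$ be an abelian locally definable group generated by a continuum. If $G$ has a definable generic set, then $G^{00}$ exists and $G/G^{00}$ is a Lie group of dimension $\dim(G)$.
\end{fact}

Definable subsets of a box have equal inner and outer measure with respect to finite unions of boxes \cite{BO}. We use this in the following form.

\begin{fact}\label{box}
If finitely many definable sets cover a box, one of them contains a sub-box.
\end{fact}

\begin{lemma}\label{deriv}
A definable map $f$ from a box to $\OO^l$ is $C^1$, with finite partial derivatives, on some sub-box.
\end{lemma}

\begin{proof}
We may assume $l=1$. The set where $f$ is not $C^1$ has empty interior, so by Fact \ref{box} we may assume that $f$ is $C^1$. Suppose that $\partial_if$ is not bounded by an integer on any sub-box. There are only countably many boxes, so by saturation there is an infinite $t$ such that $\{|\partial_if|\leq t\}$ contains no box. Its complement then contains a box, on which $f$ has an infinite increment. This is absurd.
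\end{proof}

We also use the inverse function theorem in its usual quantitative form:
\begin{itemize}
\item[$(*)$] A definable $C^1$ map on a cube of radius $\varepsilon$, whose derivative is within $1/2$ of $I$ in operator norm, is injective, and its image contains the cube of radius $\varepsilon/2$ around the image of the centre.
\end{itemize}

\begin{lemma}\label{cut}
Let $X$ be a continuum, and let $W$ be a closed set whose left translates meet $X$ in definable sets. If finitely many of these translates cover $X$, then $\langle X\rangle$ is generated by a continuum contained in $W^{-1}W$.
\end{lemma}

\begin{proof}
Let $X_1,\dots,X_l$ be the definably connected components of the intersections of $X$ with these translates. Choose $x_i\in X_i$ and put $Y=\bigcup x_i^{-1}X_i$. Each $X_i$ is closed and lies in one left coset of $\langle Y\rangle$. As $X$ is definably connected and contains $1$, we get $X\subseteq\langle Y\rangle$.
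\end{proof}

The next two lemmas and Section \ref{convexity} will also be applied in the \emph{internal setting}. There $M$ is an ultrapower of $\R$ by a non-principal ultrafilter on $\N$, and the ambient group is an ultraproduct of real Lie groups of a fixed dimension $d$. ``Definable'' means internal, and topological notions are understood internally. The proofs are the same in both settings and use only $\aleph_1$-saturation.

\begin{lemma}\label{local}
Let $s$ be a map from $B_{4\rho}\subseteq M^k$ to a group, with $s(0)=1$. Suppose that for all $x,x'\in B_\rho$ we have $s(x)^{-1}s(x')=s(z)$ for some $z$ with $|z|\leq2|x-x'|$. Then for every $r\leq\rho$ the set $s(B_r)$ generates $\langle s(B_\rho)\rangle$, and countably many of its left translates cover this group.
\end{lemma}

\begin{proof}
For the first claim, subdivide the segment from $0$ to $x$. For the second we may assume $8r\leq\rho$. Cutting $B_\rho$ into small cubes, we find a finite $F$ with $s(B_\rho)\subseteq Fs(B_r)$. The set $W=s(B_r)\cup s(B_r)^{-1}$ lies in $s(B_{2r})$, so $W^2=W^{-1}W\subseteq s(B_{8r})\subseteq Fs(B_r)$. Hence $W^{j+1}\subseteq F^js(B_r)$ for all $j\geq1$.
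\end{proof}

In the next lemma ``bounded'' means bounded by an element of $M$. Since $\OO$ is a valuation ring, finitely generated $\OO$-submodules of $M^n$ are free.

\begin{lemma}\label{fingen}
\begin{enumerate}
\item The $\OO$-span of a bounded definable set $X\subseteq M^n$ is spanned by finitely many elements of $X$.
\item If all products of the matrices $a_1,\dots,a_l$ have finite eigenvalues, then the $\OO$-algebra which they generate is a finitely generated $\OO$-module.
\item Let $H\leq\GL_n(M)$ be generated by a bounded symmetric definable set, and suppose that all its elements have finite eigenvalues. Then the $\OO$-span of $H$ is finitely generated, and $H$ is conjugate to a subgroup of $\GL_n(\OO)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Among the bases of the $M$-span of $X$ which are contained in $X$, choose one whose determinant is, in absolute value, at least half of the supremum. By Cramer's rule all points of $X$ have coordinates in $[-2,2]$.

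(2) Shirshov's theorem \cite[Section 4.2]{Ro} states that a finitely generated algebra over a commutative ring is a finite module, provided that it satisfies a monic polynomial identity and all words in the generators are integral. Matrix algebras satisfy such an identity, and our words are integral over $\OO$ by Cayley--Hamilton.

(3) The span $A$ of $H$ is finitely generated by (1) and (2), and $H$ preserves the free module $A\OO^n$.
\end{proof}

\section{Convexity and abelian quotients}\label{convexity}

In this section we work in either setting. Let $X$ be a symmetric, definably path-connected, definable set containing $1$ in a group of dimension $d$, and let $\Gamma=\bigcup_{n\in\N}X^n$.

\begin{theorem}\label{abelian}
There are a finitely generated subgroup $F\leq\Gamma$ and $n\in\N$ such that $\Gamma=F\,[\Gamma,\Gamma]\,X^n$.
\end{theorem}

The plan comes from \cite[Lemma 5.9 and Theorem 5.6]{BEM}: convexity produces discrete cyclic subgroups, and a bound on the rank stops the process. We derive both the convexity and the bound from the following statement. Put $k=2d+1$.

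\begin{fact}\label{bu}
Every definable continuous map $f\colon S^k\to\Gamma$ satisfies $f(u)=f(-u)$ for some $u$.
\end{fact}

\begin{proof}
In the internal setting, embed the Lie groups in $\R^k$ and apply the Borsuk--Ulam theorem. In the o-minimal setting, the image of $f$ is definably homeomorphic to a finite complex of dimension at most $d$, so it embeds definably in $M^k$. The Borsuk--Ulam theorem holds for definable maps. Indeed, its proof by the transfer sequence \cite[2B.6 and 2B.7]{Ha} needs only singular homology and the lifting of simplices to double covers, which are available in the o-minimal category (see \cite{EO}).
\end{proof}

The next argument is that of Hobby and Rice \cite{HR}. Burago \cite{Bu} used a similar bisection of paths to study periodic metrics.

\begin{lemma}\label{halve}
Let $c=3d+3$. Every $g\in X^N$ is congruent modulo $[\Gamma,\Gamma]$ to the square of an element of word length at most $N/2+c$.
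\end{lemma}

\begin{proof}
Write $g=x_1\cdots x_N$ and choose paths $\eta_j\colon[0,1]\to X$ from $1$ to $x_j$. Define $\eta\colon[0,N]\to\Gamma$ by $\eta(j+t)=x_1\cdots x_j\eta_{j+1}(t)$. For $a\leq b$ the increment $\eta(a)^{-1}\eta(b)$ has word length at most $b-a+3$.

Given $u\in S^k$, cut $[0,N]$ into consecutive intervals of lengths $Nu_0^2,\dots,Nu_k^2$. Let $f(u)$ be the ordered product of the increments over the intervals with $u_i>0$. This map is continuous, so $f(u)=f(-u)=h$ for some $u$. Modulo commutators $g\equiv f(u)f(-u)=h^2$. The two expressions for $h$ have total length at most $N+3(k+1)=N+2c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{abelian}]
Write $A=\Gamma/[\Gamma,\Gamma]$ additively, with the word norm given by $X$. Call $(g_1,\dots,g_r)\in\Gamma^r$ \emph{discrete} if the norm of $\sum n_ig_i\in A$ tends to infinity with $(n_i)\in\Z^r$.

There is no discrete tuple of length $k+1$. Otherwise, join $1$ to $g_i$ by a path $\eta_i$ in a power of $X$, and extend it by $\eta_i(j+t)=g_i^j\eta_i(t)$ for $j\in\Z$. Apply Fact \ref{bu} to $t\mapsto\prod_i\eta_i(t_i)$ on the sphere of radius $R\in\N$ in $M^{k+1}$. We obtain a point $t$ of this sphere such that $\sum(\lfloor t_i\rfloor-\lfloor-t_i\rfloor)g_i$ has norm bounded independently of $R$. For large $R$ this contradicts discreteness.

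Let $F$ be generated by a discrete tuple of maximal length, possibly empty. Let $|\cdot|$ be the word norm on the abelian group $A'=\Gamma/F[\Gamma,\Gamma]$. We must show that it is bounded. If not, for each $j$ there is $g\in A'$ with $|g|=2^j$. Applying Lemma \ref{halve} $j$ times, we write $g=2^jh$ with $h$ represented in $X^{1+2c}$. By the triangle inequality $|2^ih|\geq2^i$ for all $i\leq j$.

The condition $|2^ih|\geq2^i$ is a countable conjunction of definable conditions on the representative. By saturation some $h\in X^{1+2c}$ satisfies it for all $i$. By subadditivity $\inf_n|nh|/n=\lim_n|nh|/n\geq1$. Adding $h$ to our tuple therefore gives a longer discrete tuple, a contradiction.
\end{proof}

For abelian $\Gamma$, saturation now shows that $X^n$ is generic. This is the statement of Conjecture \ref{ep-conj}, and we shall apply it to central subgroups.

\section{Linear groups}\label{linear}

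We return to the o-minimal setting. In this section we show that a subgroup of $\GL_n(\OO)$ generated by a continuum has coordinates in which it looks like a Lie group of ordinary size.

\begin{theorem}\label{coord}
Let $G\leq\GL_n(\OO)$ be generated by a continuum, and let $k=\dim(G)$. There is a definable continuous injection $s\colon B_{4\rho}\to G$, with $B_{4\rho}\subseteq M^k$ and $s(0)=1$, such that:
\begin{enumerate}
\item for $x,x'\in B_\rho$ we have $s(x)^{-1}s(x')=s(a(x,x'))$, where $a$ is $C^1$ and
\begin{equation}\label{near}
\|\partial a/\partial x+I\|\leq1/2,\qquad\|\partial a/\partial x'-I\|\leq1/2;
\end{equation}
\item for every $r\leq\rho$ the set $s(B_r)$ generates $G$ and is generic in $G$.
\end{enumerate}
\end{theorem}

We start from the obvious coordinates on $\GL_n(\OO)$ and repeatedly magnify the directions which $G$ does not fill. The procedure resembles N\'eron's dilatations of group schemes, and our lattices play the role of the boxes of Nagel, Stein and Wainger \cite{NSW}.

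Put $N=n^2$. For a definable $C^1$ map $f$ with values in $\GL_n(M)$, write $Df=f^{-1}df$. Then
\[
D(fg)=\Ad(g)^{-1}Df+Dg,\qquad D(f^{-1})=-\Ad(f)Df,
\]
where products and inverses are pointwise.

\begin{definition}
A \emph{lattice} is the $\OO$-span of a basis of $\mathfrak{gl}_n(M)$. A \emph{Lie lattice} is a lattice $\Lambda$ with $[\Lambda,\Lambda]\subseteq\Lambda$. A \emph{$\Lambda$-map} is a definable $C^1$ map $f$ from some $B_r\subseteq M^m$ to $\GL_n(M)$ such that $f(0)=1$, $Df(0)\OO^m\subseteq\Lambda$, and $(Df(x)-Df(0))\OO^m\subseteq\mu\Lambda$ for all $x\in\mu^m$. A \emph{chart} for $\Lambda$ is a $\Lambda$-map $\varphi$ with $m=N$ which is injective on $\mu^N$ and satisfies $D\varphi(0)\OO^N=\Lambda$.
\end{definition}

We shrink domains without comment. In particular a chart is a diffeomorphism onto its image, and $D\varphi(x)\OO^N=\Lambda$ on its whole domain. For a chart, $\varphi^{-1}$ denotes the inverse map.

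\begin{lemma}\label{charts}
Let $\Lambda$ be a Lie lattice.
\begin{enumerate}
\item If $f$ is a $\Lambda$-map, then $\Ad f(x)$ preserves $\Lambda$ for $x$ in some $B_r$, and acts trivially on $\Lambda/\mu\Lambda$ for infinitesimal $x$. If $g$ is another $\Lambda$-map, then $(x,y)\mapsto f(x)^{\pm1}g(y)$ is a $\Lambda$-map.
\end{enumerate}
Suppose moreover that $\Lambda$ has a chart $\varphi$.
\begin{enumerate}
\setcounter{enumi}{1}
\item If $f$ is a $\Lambda$-map, then $\varphi^{-1}\circ f$ maps $\mu^m$ into $\mu^N$, with derivative congruent to $D\varphi(0)^{-1}Df(0)$ modulo $\mu$. If $m=N$ and $Df(0)\OO^N=\Lambda$, then $f$ is a chart and $f(\mu^N)=\varphi(\mu^N)$.
\item For small $r$ the group $G_\Lambda=\langle\varphi(B_r)\rangle$ depends neither on $r$ nor on $\varphi$, and $\varphi(B_r)$ is generic in it. It contains every definable $C^1$ path $\gamma\colon[0,1]\to\GL_n(M)$ with $\gamma(0)=1$ and $D\gamma(t)\in\Lambda$ for all $t$.
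\end{enumerate}
\end{lemma}

\begin{proof}
(1) The matrix $A(t)=\Ad f(tx)$ satisfies $A'=A\circ\ad(Df(tx)x)$. Work in a basis of $\Lambda$ and put $e=\max_{0\leq t\leq1}\|A(t)-I\|$. The mean value theorem gives $e\leq C|x|(1+e)$ with $C\in\N$. Hence $e\leq2C|x|$ on a small $B_r$. The last claim follows from the product rules.

(2) Consider a definable $C^1$ path $\gamma$ starting at $1$, defined on an infinitesimal interval, with $D\gamma\in\Lambda$. As long as it stays in $\varphi(B_r)$, the path $\varphi^{-1}\circ\gamma$ has finite speed, so it cannot reach the boundary of $B_r$. Therefore $\gamma$ lies in $\varphi(\mu^N)$. Applying this to the restrictions of $f$ to segments, and using the chain rule, we get the first claim. The second follows from $(*)$ after a linear change of variables in $\GL_N(\OO)$.

(3) By (1) and (2), the map $\varphi^{-1}(\varphi(x)^{-1}\varphi(x'))$ has derivative congruent to $(-I,I)$ at infinitesimal points. So Lemma \ref{local} applies to $\varphi$. Independence of $\varphi$ follows from (2). By the proof of (2), $\gamma(t)^{-1}\gamma(t')\in\varphi(B_r)$ whenever $t-t'\in\mu$. By saturation this holds whenever $|t-t'|\leq1/j$, for some $j\in\N$, which gives the last claim.
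\end{proof}

\begin{proof}[Proof of Theorem \ref{coord}]
Say that an integer $k\leq N$ is \emph{attained} if there is a Lie lattice $\Lambda$ with a chart $\varphi$ such that $G\subseteq G_\Lambda$ and $\varphi(x,0)\in G$ for all $x$ in some $B_r\subseteq M^k$. The lattice $\mathfrak{gl}_n(\OO)$ has the chart $x\mapsto1+x$, and finitely many translates of $1+B_r$ cover any definable subset of $\GL_n(\OO)$. So $0$ is attained, by Lemma \ref{cut}. Let $k$ be the largest attained integer. We shall see that it equals $\dim(G)$.

Put $s(x)=\varphi(x,0)$ and $\tau(y)=\varphi(0,y)$. By Lemma \ref{charts} we may assume that $\varphi(x,y)=\tau(y)s(x)$. Fix $R\leq1$ such that, on $B_R$, the map $\varphi$ is injective, $D\varphi$ maps $\OO^N$ onto $\Lambda$, and $s$ takes values in $G$ and normalizes $\Lambda$. For some $\rho\leq R/4$ and all $x,x'\in B_\rho$ we can write
\begin{equation}\label{defect}
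s(x)^{-1}s(x')=\tau(b(x,x'))\,s(a(x,x')),
\end{equation}
where $(a,b)$ is $C^1$ with values in $B_R$, $a(x,x)=0$, and \eqref{near} holds.

By Lemmas \ref{cut} and \ref{charts}(3), $G$ is generated by a continuum $Y\subseteq\varphi(B_\rho)$. Let $E\subseteq M^{N-k}$ be the union of $b(B_\rho\times B_\rho)$ and the projection of $\varphi^{-1}(Y)$. It is definably compact and definably connected, and contains $0$. Moreover $\tau(E)\subseteq G$, and $\tau(E)\cup s(B_\rho)$ generates $G$. Put
\[
\delta=\max\{|y|:y\in E\}\leq R.
\]
If $\delta=0$, then \eqref{defect} gives (1), Lemma \ref{local} gives (2), and (2) gives $k=\dim(G)$. We assume $\delta>0$, and reach a contradiction by showing that $k+1$ is attained.

\medskip\noindent\emph{Step 1: a new Lie lattice.}
For $x\in B_R$ and $|y|\leq1$ put $\psi(x,y)=\varphi(x,\delta y)$. Then
\[
D\psi(x,y)\OO^N=Ds(x)\OO^k+\delta\Lambda=:\Lambda_x.
\]
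Each $\Lambda_x$ has determinant $\delta^{N-k}$ with respect to $\Lambda$, up to a unit of $\OO$. Equation \eqref{defect} reads $s(x)^{-1}s(x')=\psi(a,b/\delta)$. By Lemma \ref{deriv}, $b/\delta$ has finite derivatives on a box $U\times U'\subseteq B_\rho\times B_\rho$. Differentiating there with respect to $x'$ and to $x$, and recalling that $s$ normalizes $\delta\Lambda$, we get
\[
\Lambda_{x'}\subseteq\Lambda_{a(x,x')},\qquad\Ad(s(x')^{-1}s(x))\Lambda_x\subseteq\Lambda_{a(x,x')}.
\]
Both inclusions are equalities, by comparison of determinants.

Let $(x_0,x_0')$ be the centre of $U\times U'$. By \eqref{near} and $(*)$, for each $x'$ in a small box $Q$ around $x_0'$ there is $x\in U$ with $a(x,x')=a(x_0,x_0')$. Hence $\Lambda_{x'}$ is a constant lattice $\Lambda_1$ for $x'\in Q$. The lattice $\Ad(s(x'))\Lambda_1=\Ad(s(x_0))\Lambda_{x_0}$ is constant on $Q$ as well.

With respect to bases of these two lattices, $Ds$, $\Ad(s)$ and $\Ad(s)^{-1}$ are matrices with finite entries on $Q$. Shrinking $Q$, we may assume by Lemma \ref{deriv} that their derivatives are finite. Since $\partial_i\Ad(s)=\Ad(s)\circ\ad(Ds\,e_i)$, it follows that $[Ds(x)\OO^k,\Lambda_1]\subseteq\Lambda_1$ for $x\in Q$. Also $[\delta\Lambda,\Lambda_1]\subseteq\delta\Lambda$. Thus $\Lambda_1$ is a Lie lattice.

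Let $x_1$ be the centre of $Q$, and put
\[
s_1(x)=s(x_1)^{-1}s(x_1+x),\qquad\tau_1(y)=s(x_1)^{-1}\tau(\delta y)s(x_1).
\]
The map $s_1$ is a $\Lambda_1$-map by the choice of $Q$. So is $\tau_1$, because $\delta\Lambda\subseteq\Lambda_1$. Therefore
\[
\varphi_1(x,y)=\tau_1(y)s_1(x)=s(x_1)^{-1}\psi(x_1+x,y)
\]
is a $\Lambda_1$-map, and the second expression shows that it is a chart.

\medskip\noindent\emph{Step 2: $G\subseteq G_{\Lambda_1}$.}
For $y\in E$ the path $\gamma(t)=\tau(ty)$ has $D\gamma\in\delta\Lambda$. So $\tau(E)\subseteq G_{\Lambda_1}$ by Lemma \ref{charts}(3). For $x$ in a small cube we have $s_1(x)\in G_{\Lambda_1}$, and hence $s(a(x_1,x_1+x))\in G_{\Lambda_1}$ by \eqref{defect}. By $(*)$ this gives $s(B_r)\subseteq G_{\Lambda_1}$ for some $r$. Using \eqref{defect} again, $s(x)^{-1}s(x')\in G_{\Lambda_1}$ whenever $x,x'\in B_\rho$ and $|x-x'|\leq r/2$. Hence $s(B_\rho)\subseteq G_{\Lambda_1}$, as required.

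\medskip\noindent\emph{Step 3: a new direction.}
The set $E/\delta$ is definably connected and contains both $0$ and a point of norm $1$. By definable choice there is a definable map $e\colon[0,1]\to E/\delta$, one of whose coordinates is $t$ or $-t$. Put $c(t)=\tau(\delta e(t))\in G$. Apply Lemma \ref{deriv} twice. We find a subinterval with rational endpoints and centre $t_0$ on which $e'$ is finite, so that $Dc\in\delta\Lambda$, and on which the derivative of $Dc$ also lies in $\delta\Lambda$. Then
\[
c_1(t)=s(x_1)^{-1}c(t_0)^{-1}c(t_0+t)s(x_1)
\]
is a $\Lambda_1$-map with values in $G$. For the isomorphism $T=D\psi(x_1,e(t_0))\colon\OO^N\to\Lambda_1$ we have
\[
Ds_1(0)u=T(u,0),\qquad Dc_1(0)=T(0,e'(t_0)).
\]
One coordinate of $e'(t_0)$ is $\pm1$. So $Dc_1(0)$ and the $k$ columns of $Ds_1(0)$ are independent modulo $\mu\Lambda_1$. Complete them to a basis of $\Lambda_1$ by $N-k-1$ columns of $D\varphi_1(0)$, and let $\tau_2$ be the restriction of $\varphi_1$ to the corresponding coordinates. By Lemma \ref{charts}, $(x,t,y)\mapsto\tau_2(y)c_1(t)s_1(x)$ is a chart for $\Lambda_1$. It takes values in $G$ when $y=0$, so $k+1$ is attained.
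\end{proof}

\begin{corollary}\label{linear00}
In Theorem \ref{coord}, $G^{00}$ exists and $s(x)G^{00}=s(x+\mu^k)$ for $x\in B_{\rho/2}$. The quotient $G/G^{00}$ is a Lie group of dimension $k$.
\end{corollary}

\begin{proof}
By (1) and $(*)$, the type-definable set $P=s(\mu^k)$ is a subgroup with the stated cosets. By (2) it has bounded index.

Let $P'$ be another type-definable subgroup of bounded index, and let $W\supseteq P'$ be definable. Choose a definable $W_1\supseteq P'$ with $W_1^{-1}W_1\subseteq W$. Finitely many left translates of $W_1$ cover $s(B_{\rho/2})$. By Fact \ref{box} one of them contains a coset of $P$, so $P\subseteq W$. Hence $P\subseteq P'$, and $P=G^{00}$.

The map $\st(x)\mapsto s(x)G^{00}$ is a continuous injection of a compact real cube onto a neighbourhood of $1$. So $G/G^{00}$ is locally Euclidean of dimension $k$, and is therefore a Lie group \cite{MZ}.
\end{proof}

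\section{Generic sets and Lie quotients}\label{generic}

We can now prove the first main result.

\begin{theorem}\label{main-def}
For a connected locally definable group $G$ generated by a definably compact set, the following are equivalent:
\begin{enumerate}
\item $G$ has a definable generic set.
\item For every $g\in G$, all eigenvalues of $\Ad(g)$ are finite.
\item $G^{00}$ exists.
\end{enumerate}
If these hold, $G/G^{00}$ is a connected real Lie group of dimension $\dim(G)$.
\end{theorem}

A definable set containing $G^{00}$ is generic, so (3) implies (1). For the other implications let $d=\dim(G)$, let $Z$ be the centre of $G$, and put $H=\Ad(G)\leq\GL_d(M)$.

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Suppose that $h=\Ad(g)$ has an infinite eigenvalue. The Lie algebra $\mathfrak h\subseteq\mathfrak{gl}_d(M)$ of $H$ is the quotient of $\fg$ by the Lie algebra of $Z$, on which $h$ is trivial. So conjugation by $h$ has an infinite eigenvalue on $\mathfrak h$. Let $\lambda$ be the largest absolute value of its eigenvalues on $\mathfrak h$. Let $\mathfrak u\subseteq\mathfrak h$ be the real part of the sum of the generalized eigenspaces for the eigenvalues of absolute value $\lambda$.

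Eigenvalues of conjugation multiply under matrix products. Hence $[\mathfrak u,\mathfrak u]=0$ and $\mathfrak u$ consists of nilpotent matrices. So $\exp$ is a polynomial isomorphism from $\mathfrak u$ onto a closed abelian group $U$. The product map $U\times H\to\GL_d(M)$ has constant rank $\dim(\mathfrak u+\mathfrak h)=\dim(H)$. Its fibre over $1$ therefore has dimension $\dim(U)$. It follows that $A=\{v\in\mathfrak u:\exp v\in H\}$ is an open subgroup of $\mathfrak u$. It is invariant under conjugation by $h$.

Let $Y\subseteq H$ be the image of a definable generic subset of $G$. It is generic in $H$, and it is bounded because it lies in a power of a definably compact set. Then $W=\{v\in\mathfrak u:\exp v\in Y^{-1}Y\}$ is bounded and generic in $A$. In particular it has non-empty interior. Choose a parallelepiped $P\subseteq W$ whose volume is more than half of the supremum of such volumes.

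The parallelepiped $hPh^{-1}\subseteq A$ has volume $\lambda^{\dim\mathfrak u}\vol(P)$, and finitely many translates of $W$ cover it. By Fact \ref{box}, $W$ contains a parallelepiped of volume $q\lambda^{\dim\mathfrak u}\vol(P)$ for some rational $q>0$. As $\lambda$ is infinite, this contradicts the choice of $P$.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(3)$ and of the last assertion]
By Lemma \ref{fingen}(3) we may assume $H\leq\GL_d(\OO)$. Let $s$, $a$ and $k=\dim(H)$ be given by Theorem \ref{coord}.

We first lift $s$. Choose a definable $\sigma_0\colon B_\rho\to G$ with $\Ad\circ\sigma_0=s$. By Fact \ref{box} it is continuous on a box, with centre $p$ say. By $(*)$, the formula $\sigma(a(p,x))=\sigma_0(p)^{-1}\sigma_0(x)$ defines a continuous lift $\sigma$ of $s$ on some $B_r$, with $\sigma(0)=1$. Shrinking $\rho$, we may assume that $\sigma$ is defined on $B_{4\rho}$ and that the coset formula of Corollary \ref{linear00} holds there. For $x,x'\in B_\rho$ define $c(x,x')\in Z$ by
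\[
\sigma(x)^{-1}\sigma(x')=\sigma(a(x,x'))\,c(x,x').
\]

\medskip\noindent{\bf Claim.} $Z^{00}$ exists and $Z/Z^{00}$ is a Lie group of dimension $d-k$.
\medskip

Apply Lemma \ref{cut} to $\Ad^{-1}(s(B_{\rho/4}))$. It shows that $G$ is generated by a continuum $Y\subseteq\Ad^{-1}(s(B_\rho))$. The values of $c$ and the elements $\sigma(s^{-1}(\Ad y))^{-1}y$, for $y\in Y$, form a continuum in $Z$. Let $Z_1$ be the group which it generates.

The set $\sigma(B_\rho)$ generates $G$ modulo $Z_1$, and Lemma \ref{local} applies to $\sigma$ modulo $Z_1$. So countably many left translates of $\sigma(B_\rho)Z_1$ cover $G$. As $s$ is injective, each of them meets $Z$ in at most one coset of $Z_1$. Thus $Z_1$ has countable index in $Z$. It therefore has dimension $d-k$ and, by saturation, meets each definable subset of $Z$ in a definable set. By Theorem \ref{abelian}, $Z_1$ has a definable generic set. Fact \ref{ep} now gives the claim, with $Z^{00}=Z_1^{00}$.

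\medskip
Fix a metric on $Z/Z^{00}$. For each $j\geq1$, the range of $c$ is covered by finitely many definable sets whose images in $Z/Z^{00}$ have diameter less than $1/j$. By Fact \ref{box} there are boxes $Q_j\subseteq B_\rho\times B_\rho$, each in the interior of the previous one, such that the image of $c(Q_j)$ has diameter less than $1/j$. Take $(x_0,x_0')\in\bigcap_jQ_j$. Then $c$ is constant modulo $Z^{00}$ on $(x_0+\mu^k)\times(x_0'+\mu^k)$. Put
\begin{gather*}
P=\sigma(x_0+\mu^k)\,\sigma(x_0)^{-1}Z^{00},\qquad P'=\sigma(x_0'+\mu^k)\,\sigma(x_0')^{-1}Z^{00},\\
P''=\sigma(x_0)\,\sigma(a(x_0,x_0')+\mu^k)\,c(x_0,x_0')\,\sigma(x_0')^{-1}Z^{00}.
\end{gather*}
We have $P^{-1}P'\subseteq P''$ and $1\in P\cap P'$. By Corollary \ref{linear00} and the normality of $H^{00}$, each of $P^{-1}$, $P'$ and $P''$ consists of exactly one coset of $Z^{00}$ above each point of $H^{00}$. So the three sets are equal and closed under products, and they form a subgroup. This subgroup $P'$ is type-definable, maps onto $H^{00}$, and meets $Z$ in $Z^{00}$. Hence it has bounded index in $G$.

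A type-definable subgroup of $P'$ of bounded index contains $Z^{00}$ and maps onto $H^{00}$, so it equals $P'$. Therefore $P'=G^{00}$.

By the open mapping theorem for $\sigma$-compact locally compact groups, $G/G^{00}$ is a topological extension of $H/H^{00}$ by $Z/Z^{00}$. An extension of a Lie group by a Lie group is a Lie group, here of dimension $k+(d-k)$. An open subgroup of $G/G^{00}$ pulls back to a compatible subgroup of countable index, which must be $G$. So $G/G^{00}$ is connected.
\end{proof}

\begin{corollary}\label{approx}
Let $X$ be a symmetric continuum in a locally definable group $G$.
\begin{enumerate}
\item If $X$ is an approximate subgroup, then $\langle X\rangle^{00}$ exists and $\langle X\rangle/\langle X\rangle^{00}$ is a Lie group of dimension $\dim(X)$.
\item If $G$ is nilpotent, or is a definably compact definable group, then some power of $X$ is an approximate subgroup.
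\end{enumerate}
\end{corollary}

\begin{proof}
In (1), $X$ is generic in $\langle X\rangle$ and so has the same dimension. In (2), it suffices to check that the eigenvalues of $\Ad(G)$ are finite. If $G$ is nilpotent, differentiating an iterated commutator shows that $\Ad(g)$ is unipotent. If $G$ is definably compact, the spectral radius of $\Ad(g)$ has a maximum $r$, and $r^2\leq r$.
\end{proof}

\section{Avoiding o-minimality}\label{real}

In this section we consider arbitrary subsets of real Lie groups.

\begin{theorem}\label{main-real}
For all $d\in\N$ and $\lambda\geq1$ there are $m,K\in\N$ with the following property. Let $G$ be a real Lie group of dimension $d$, and let $X\subseteq G$ be path-connected and symmetric, with $1\in X$. Suppose that for all $n$ and all $g\in X^n$ the eigenvalues of $\Ad(g)$ have absolute value at most $\lambda^n$. Then $X^{2m}$ is covered by $K$ left translates of $X^m$.
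\end{theorem}

We shall pass to an ultraproduct and look for a generic set. Lemmas \ref{deriv} and \ref{cut} are no longer available: for instance, a path may wind an infinite number of times around a torus. We show instead that the group has a normal subgroup which comes from a finitely generated Lie algebra over $\OO$ and has abelian quotient. All the winding is then dealt with by Theorem \ref{abelian}.

We need two properties of the exponential map. Note that only $\ad v$, and not $v$, is required to be small.

\begin{fact}\label{exp}
Let $G$ be a real Lie group, with a Euclidean norm on $\fg$.
\begin{enumerate}
\item If $\|\ad u\|,\|\ad v\|<1/4$, then $\exp u\exp v=\exp(u*v)$, where
\[
u*v=u+\int_0^1\Psi(e^{\ad u}e^{t\ad v})\,v\,dt,\qquad\Psi(z)=\frac{z\log z}{z-1}.
\]
\item Let $\eta$ be a path starting at $1$ with $\|\Ad\eta(t)-I\|\leq\varepsilon\leq1/10$ for all $t$. Then $\eta=\exp\circ\,\ell$ for a path $\ell$ in $\fg$ starting at $0$ with $\ad\ell(t)=\log\Ad\eta(t)$. In particular $\|\ad\ell(t)\|\leq2\varepsilon$. The path $\ell$ depends continuously on $\eta$.
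\end{enumerate}
\end{fact}

\begin{proof}
Near $0$, (1) is the integral form of the Baker--Campbell--Hausdorff formula. Both sides are analytic on the given convex domain.

For (2), on $\{\|\ad v\|<1\}$ the left-trivialized differential $(1-e^{-\ad v})/\ad v$ of $\exp$ has an inverse of norm at most $4$. So for $\|\ad v\|\leq1/2$ the map $\exp$ has a local section through $v$, defined on a ball around $\exp v$ whose radius, in the left-invariant metric, does not depend on $v$. Lift $\eta$ step by step. As long as $\|\ad\ell\|\leq1/2$ we have $\ad\ell=\log\Ad\eta$, which has norm at most $2\varepsilon<1/2$. So the process never stops.
\end{proof}

\subsection*{The ultraproduct}
It suffices to find $\nu=\nu(d,\lambda)$ such that, whenever $X$ satisfies the hypotheses and has the special form $\gamma([0,1])\cup\gamma([0,1])^{-1}$ for a path $\gamma$ starting at $1$, some $X^j$ with $1\leq j\leq\nu$ is a $\nu$-approximate subgroup.

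Indeed, let $X$ be general. A finite subset of $X^{4\nu}$ lies in $X_1^{4\nu}$ for some special $X_1\subseteq X$, so it is covered by $K=\nu^{4\nu}$ left translates of $X^\nu$. Hence a set $F\subseteq X^{4\nu}$ with $f^{-1}f'\notin X^{2\nu}$ for distinct $f,f'\in F$ has at most $K$ elements. For a maximal such $F$ we have $X^{4\nu}\subseteq FX^{2\nu}$, and we can take $m=2\nu$.

Suppose that no $\nu$ works, and take an ultraproduct of counterexamples. We are now in the internal setting. We have an internal Lie group $G$, with Lie algebra $\fg$ over $M$, an internal path $\gamma$, the corresponding set $X$, and $\Gamma=\bigcup_{n\in\N}X^n$. All elements of $\Ad(\Gamma)$ have finite eigenvalues. By saturation and \L o\'s's theorem, we reach a contradiction if we show that countably many left translates of some $X^j$ cover $\Gamma$.

By Lemma \ref{fingen}(3), $\Ad(\Gamma)\subseteq\GL_d(\OO)$ in a suitable basis of $\fg$. Put $\pi=\st\circ\Ad\colon\Gamma\to\GL_d(\R)$. We can arrange that $\pi$ is completely reducible. First change the basis by a real matrix, so that $\pi$ is block upper triangular with irreducible diagonal blocks. The entries of $\Ad(X)$ below these blocks are bounded by one infinitesimal $\epsilon>0$. Multiply the basis vectors of the $i$-th block by $\epsilon^{i/(2d)}$. This leaves the diagonal blocks of $\Ad(X)$ unchanged and makes all other entries infinitesimal.

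We declare the resulting basis orthonormal. The set $\pi(X)$ is connected, so the closure $L$ of $\pi(\Gamma)$ is a connected Lie group. It acts completely reducibly, so its Lie algebra $\mathfrak l$ is reductive.

We shall use the following consequence of Lemma \ref{fingen}.
\begin{itemize}
\item[$(**)$] Let $E\subseteq\fg$ be internally compact, with $\|\ad v\|$ finite for all $v\in E$. Then the $\OO$-Lie algebras generated by $E$ and by $\Ad(\Gamma)E$ are finitely generated $\OO$-modules.
\end{itemize}
Indeed, in both cases the generating set spans a module with finitely many generators $v_i$, by parts (1) and (3) of that lemma. The Lie algebra is $\sum_iAv_i$, where $A$ is the associative $\OO$-algebra generated by the $\ad v_i$, and part (2) applies to $A$.

\subsection*{Small paths}
The next lemma replaces the differentiability used in Section \ref{linear} by a degree argument. For sums of curves in a vector space, compare \cite{EP2}.

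\begin{lemma}\label{small}
Let $Y\subseteq\fg$ be internally compact and internally path-connected, with $0\in Y$ and $\|\ad y\|\in\mu$ for all $y\in Y$. Let $\Lambda$ be the $\OO$-Lie algebra generated by $Y$. Then $\exp\Lambda\subseteq\langle\exp Y\rangle$.
\end{lemma}

\begin{proof}
By $(**)$, $\Lambda$ is free of finite rank $k$. Write $v\mapsto\bar v$ for the reduction onto the real Lie algebra $\mathfrak n=\Lambda/\mu\Lambda$. For $v\in\Lambda$ the norm, and hence the eigenvalues, of $\ad v$ are infinitesimal. So $\mathfrak n$ is nilpotent by Engel's theorem.

Let $u,v\in\Lambda$ and $t\in[0,1]$. In a basis of $\Lambda$, the restriction of $e^{\ad u}e^{t\ad v}$ to the $M$-span of $\Lambda$ is a finite matrix with unipotent standard part. The matrix function $\Psi$ is continuous near unipotent matrices. Hence $u*v\in\Lambda$, and $\overline{u*v}=\bar u*\bar v$, the product in the simply connected nilpotent group $(\mathfrak n,*)$.

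Let $\mathfrak n=\mathfrak n_1\supseteq\mathfrak n_2\supseteq\cdots$ be the lower central series. The quotient $\mathfrak n_w/\mathfrak n_{w+1}$ is spanned by the iterated $*$-commutators of $w$ elements of $\bar Y$. Choose iterated $*$-commutators $e_1,\dots,e_k$ of elements of $Y$, of lengths $w_1\leq\dots\leq w_k$, such that those of length $w$ give a basis of $\mathfrak n_w/\mathfrak n_{w+1}$. They form a basis of $\Lambda$.

In the commutator $e_i$, replace the last entry $y$ by a path in $Y$ from $0$ to $y$. This gives an internal path $c_i\colon[0,1]\to\Lambda$ from $0$ to $e_i$, whose reduction lies in a bounded subset of $\mathfrak n_{w_i}$. Extend it by $c_i(j+t)=(je_i)*c_i(t)$ for $j\in\Z$. For $t\in\OO^k$ put
\[
f(t)=c_1(t_1)*\cdots*c_k(t_k),
\]
bracketed from the left. Then $\exp f(t)\in\langle\exp Y\rangle$, and $f$ is internal and continuous on every box.

Since $\mathfrak n_w$ is central modulo $\mathfrak n_{w+1}$, the $i$-th coordinate of $f(t)$ differs from $t_i$ by at most a real constant, which depends only on bounds for the $t_j$ with $w_j<w_i$. Given $v\in\Lambda$, we can therefore choose integers $R_1,R_2,\dots$ in turn so that, on the box $\prod_i[-R_{w_i},R_{w_i}]$, the $i$-th coordinate of $f-v$ is negative on the face $t_i=-R_{w_i}$ and positive on the face $t_i=R_{w_i}$. By the Poincar\'e--Miranda theorem, applied internally, $f$ takes the value $v$.
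\end{proof}

Define
\[
\mathcal L=\{v\in\fg:\|\ad v\|\in\OO\text{ and }\exp(tv)\in\Gamma\text{ for all }t\in\OO\}.
\]

\begin{lemma}\label{liealg}
$\mathcal L$ is an $\Ad(\Gamma)$-invariant $\OO$-Lie algebra. Moreover there is a real $\varepsilon_0\in(0,1/10]$ such that, if $\eta$ is an internal path in $\Gamma$ starting at $1$ with $\|\Ad\eta(t)-I\|\leq\varepsilon_0$ for all $t$, then its lift $\ell$ lies in $\mathcal L$.
\end{lemma}

\begin{proof}
Consider the following internal property of a hyperinteger $q$. For every internally compact, internally path-connected $Y\subseteq\fg$ containing $0$, with $\|\ad y\|\leq1/q$ on $Y$, we have
\[
\exp t(y+y'),\ \exp t[y,y']\ \in\ \big(\exp(Y\cup-Y)\big)^q\qquad(y,y'\in Y,\ |t|\leq1).
\]
By Lemma \ref{small} it holds for every infinite $q$. Hence it holds for some finite $q\geq5$.

For $v,w\in\mathcal L$, apply it to $Y=[0,r]v\cup[0,r]w$ with $r$ a small positive rational. This shows that $v+w$ and $[v,w]$ lie in $\mathcal L$. Invariance under $\OO$ and $\Ad(\Gamma)$ is clear. For the last claim take $\varepsilon_0=1/(2q)$, $Y=\ell([0,1])$ and $y'=0$.
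\end{proof}

\begin{lemma}\label{normal}
There is an $\Ad(\Gamma)$-invariant Lie subalgebra $\Lambda\subseteq\mathcal L$, finitely generated as an $\OO$-module, such that $[\Gamma,\Gamma]\subseteq\langle\exp\Lambda\rangle$.
\end{lemma}

\begin{proof}
For $v\in\mathcal L$ and real $t$ we have $\pi(\exp tv)=e^{t\,\st\ad v}$. So $\mathfrak i=\st\ad(\mathcal L)$ is a subspace of $\mathfrak l$. It is invariant under $L$, hence an ideal. Let $\mathfrak j$ be a complementary ideal of the reductive algebra $\mathfrak l$. The corresponding analytic subgroups $L_{\mathfrak i}$ and $L_{\mathfrak j}$ commute, and $L=L_{\mathfrak i}L_{\mathfrak j}$. Choose $v_1,\dots,v_l\in\mathcal L$ whose images span $\mathfrak i$, and let $E_0=\bigcup_i[-1,1]v_i$. Then $\pi\langle\exp E_0\rangle=L_{\mathfrak i}$. Hence every element of $\Gamma$ can be written as $gz$, with $g\in\langle\exp E_0\rangle$, $z\in\Gamma$ and $\pi(z)\in L_{\mathfrak j}$.

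For $z\in\Gamma$ consider the path $\eta_z(t)=z\gamma(t)z^{-1}\gamma(t)^{-1}$. We claim that $\pi\circ\eta_z$ is constant if $\pi(z)\in L_{\mathfrak j}$. It takes values in $S=[L_{\mathfrak j},L_{\mathfrak j}]$, which is a semisimple analytic subgroup of $\GL_d(\R)$ and is therefore closed. If it is not constant, choose a small real $\varepsilon\in(0,\varepsilon_0]$ and stop $\eta_z$ at the first $t$ with $\|\Ad\eta_z(t)-I\|=\varepsilon$. By Lemma \ref{liealg}, $\log\pi(\eta_z(t))$ is a non-zero element of $\mathfrak i$. For $\varepsilon$ small enough it also lies in the Lie algebra of $S$, which is contained in $\mathfrak j$. This contradiction proves the claim.

For $n\in\N$ let
\[
Z_n=\{z\in X^n:\|\Ad\eta_z(t)-I\|\leq\varepsilon_0\text{ for all }t\}.
\]
By the claim, the internal sets $(\exp E_0)^nZ_n$ cover $X$. By saturation one of them contains $X$. Fix such an $n$, and let $E_1$ be the union of the lifts of the paths $\eta_z$, $z\in Z_n$. It is internally compact by Fact \ref{exp}(2), and it lies in $\mathcal L$ by Lemma \ref{liealg}.

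Let $\Lambda\subseteq\mathcal L$ be the $\OO$-Lie algebra generated by $\Ad(\Gamma)(E_0\cup E_1)$. By $(**)$ it is a finitely generated module. The group $\langle\exp\Lambda\rangle$ is normal in $\Gamma$. The quotient is generated by the image of $Z_n$, and also by the image of $\gamma$. These two images commute, so the quotient is abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-real}]
Take $\Lambda$ as in Lemma \ref{normal}, and identify it with $\OO^k$ by choosing a basis. Its structure constants are finite. So for some rational $\rho>0$ the Baker--Campbell--Hausdorff series converges internally on $B_\rho$, and $|(-u)*v|\leq2|u-v|$ there. The set $\exp B_\rho$ generates $\langle\exp\Lambda\rangle$. By Lemma \ref{local}, $\langle\exp\Lambda\rangle=F'\exp B_\rho$ for a countable set $F'$. By saturation $\exp B_\rho\subseteq X^{n'}$ for some $n'$. Now Theorem \ref{abelian} gives
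\[
\Gamma=F\,[\Gamma,\Gamma]\,X^n\subseteq FF'X^{n'+n},
\]
with $FF'$ countable. This is the desired contradiction.
\end{proof}

\section{Consequences for invariant metrics}\label{metrics}

By a theorem of Guivarc'h and Jenkins \cite{Gu,Je}, a connected Lie group has polynomial growth if and only if all eigenvalues of all the maps $\Ad(g)$ have absolute value $1$. Compact groups and nilpotent groups are examples. The next corollary therefore contains Conjecture \ref{egs}.

\begin{corollary}\label{doubling}
For every $d$ there is $K(d)$ with the following property. Let $G$ be a connected Lie group of dimension $d$ and polynomial growth, with a left-invariant length metric inducing its topology. Then every ball of radius $2r$ is covered by $K(d)$ balls of radius $r$. In particular the Haar measure satisfies
\[
\vol B(2r)\leq K(d)\vol B(r)\qquad\text{for all }r>0.
\]
\end{corollary}

\begin{proof}
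Take $m$ and $K$ from Theorem \ref{main-real} with $\lambda=1$. Let $X$ be the open ball of radius $r/m$ around $1$. It is symmetric by left invariance. Since the metric is a length metric, $X$ is path-connected and $X^j=B(jr/m)$ for all $j$.
\end{proof}

This includes sub-Riemannian and Finsler metrics. Polynomial growth is necessary, since it follows from the doubling inequality.

\begin{corollary}\label{homog}
For every $n\geq1$ there is $D(n)$ such that every compact connected homogeneous Riemannian manifold of dimension $n$ satisfies $\vol B(2r)\leq D(n)\vol B(r)$ for all $r>0$. The first non-zero eigenvalue $\lambda_1$ of its Laplacian satisfies
\[
\pi^2/4\leq\lambda_1\diam^2\leq16D(n).
\]
\end{corollary}

\begin{proof}
The identity component $G$ of the isometry group is compact, transitive, and of dimension at most $n(n+1)/2$. It has a left-invariant metric for which an orbit map is a Riemannian submersion. This map sends balls onto balls of the same radius, so Corollary \ref{doubling} gives the first claim.

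The lower bound on $\lambda_1$ is due to Li \cite{Li}. The upper bound follows from doubling by a standard argument (see \cite{EGS}). Take two points $p_1,p_2$ at distance $\diam=2r$. The functions $\max(0,r-\operatorname{dist}(p_i,\cdot))$ are non-zero on disjoint sets, and each has Rayleigh quotient at most
\[
\frac{\vol B(r)}{(r/2)^2\vol B(r/2)}\leq\frac{4D(n)}{r^2}.\qedhere
\]
\end{proof}

\section{Examples and questions}\label{examples}

The first example answers Question \ref{bep-q} in the negative.

\begin{example}\label{affine}
Let $t\in M$ be positive and infinite. Let $G$ be the group generated by the affine maps $x\mapsto ax+b$ with $1/t\leq a\leq t$ and $|b|\leq1$. It is connected, two-dimensional and generated by a definably compact semialgebraic set. Its adjoint representation has the eigenvalue $t$, so by Theorem \ref{main-def} it has no definable generic set. This can also be seen directly, since its subgroup of translations is $\bigcup_n[-t^n,t^n]$.
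\end{example}

\begin{example}
Definable compactness of the generating set is needed in Theorem \ref{main-def}. The group $\mathrm{SL}_2(M)$ is definable, hence generic in itself, but it has infinite adjoint eigenvalues and equals its own $G^{00}$.
\end{example}

\begin{example}
In Theorem \ref{main-real} connectedness is needed, as one sees from a finite set generating a non-abelian free subgroup of $\mathrm{SO}(3)$. The exponent $m$ must be at least $d$, as one sees from $X=\bigcup_i[-1,1]e_i\subseteq\R^d$.
\end{example}

Our proofs leave the following questions open.

\begin{question}
\begin{enumerate}
\item How fast does $K(d)$ grow? The ultraproduct argument gives no explicit bound.
\item Can the exponent $m$ in Theorem \ref{main-real} be chosen independently of $\lambda$?
\item In an arbitrary o-minimal expansion of a field, can the power in Corollary \ref{approx}(2) be bounded in terms of the dimension alone?
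\end{enumerate}
\end{question}

\begin{thebibliography}{BOPP}

\bibitem[BEP]{BEP} E. Baro, P. Eleftheriou and Y. Peterzil, \emph{Locally definable subgroups of semialgebraic groups}, J. Math. Log. 20 (2020), 2050009.

\bibitem[BEM]{BEM} A. Berarducci, M. Edmundo and M. Mamino, \emph{Discrete subgroups of locally definable groups}, Selecta Math. 19 (2013); arXiv:1202.5649.

\bibitem[BO]{BO} A. Berarducci and M. Otero, \emph{An additive measure in o-minimal expansions of fields}, Q. J. Math. 55 (2004).

\bibitem[BOPP]{BOPP} A. Berarducci, M. Otero, Y. Peterzil and A. Pillay, \emph{A descending chain condition for groups definable in o-minimal structures}, Ann. Pure Appl. Logic 134 (2005).

\bibitem[BGT]{BGT} E. Breuillard, B. Green and T. Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[Bu]{Bu} D. Burago, \emph{Periodic metrics}, Adv. Soviet Math. 9 (1992).

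\bibitem[EO]{EO} M. Edmundo and M. Otero, \emph{Definably compact abelian groups}, J. Math. Log. 4 (2004).

\bibitem[EGS1]{EGS} N. Eldredge, M. Gordina and L. Saloff-Coste, \emph{Left-invariant geometries on $\mathrm{SU}(2)$ are uniformly doubling}, Geom. Funct. Anal. 28 (2018).

\bibitem[EGS2]{EGS2} N. Eldredge, M. Gordina and L. Saloff-Coste, \emph{Uniform doubling for abelian products with $\mathrm{SU}(2)$}, preprint, 2024.

\bibitem[EP1]{EP1} P. Eleftheriou and Y. Peterzil, \emph{Definable quotients of locally definable groups}, Selecta Math. 18 (2012), 885--903.

\bibitem[EP2]{EP2} P. Eleftheriou and Y. Peterzil, \emph{Lattices in locally definable subgroups of $\langle R^n,+\rangle$}, Notre Dame J. Form. Log. 54 (2013).

\bibitem[Gu]{Gu} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).

\bibitem[Ha]{Ha} A. Hatcher, \emph{Algebraic Topology}, Cambridge University Press, 2002.

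\bibitem[HR]{HR} C. Hobby and J. Rice, \emph{A moment problem in $L_1$ approximation}, Proc. Amer. Math. Soc. 16 (1965).

\bibitem[Hr]{Hr} E. Hrushovski, \emph{Stable group theory and approximate subgroups}, J. Amer. Math. Soc. 25 (2012).

\bibitem[HPP]{HPP} E. Hrushovski, Y. Peterzil and A. Pillay, \emph{Groups, measures, and the NIP}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Je]{Je} J. Jenkins, \emph{Growth of connected locally compact groups}, J. Funct. Anal. 12 (1973).

\bibitem[La]{La} E. Lauret, \emph{Diameter and Laplace eigenvalue estimates for left-invariant metrics on compact Lie groups}, Potential Anal. 58 (2023).

\bibitem[Li]{Li} P. Li, \emph{Eigenvalue estimates on homogeneous manifolds}, Comment. Math. Helv. 55 (1980).

\bibitem[MZ]{MZ} D. Montgomery and L. Zippin, \emph{Topological Transformation Groups}, Interscience, 1955.

\bibitem[NSW]{NSW} A. Nagel, E. Stein and S. Wainger, \emph{Balls and metrics defined by vector fields I}, Acta Math. 155 (1985).

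\bibitem[PPS]{PPS} Y. Peterzil, A. Pillay and S. Starchenko, \emph{Definably simple groups in o-minimal structures}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[Ro]{Ro} L. Rowen, \emph{Polynomial Identities in Ring Theory}, Academic Press, 1980.

\end{thebibliography}

\end{document}
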